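\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{fct}[thm]{Fact}
\newtheorem*{clm}{Claim}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{dsc}[thm]{Discussion}

\newcommand{\Q}{\mathbb Q}
\newcommand{\fC}{\mathfrak C}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\NTP}{\mathrm{NTP}_2}
\newcommand{\SOP}{\mathrm{SOP}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{On the strict order property in strong theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every strong theory, in particular every theory of finite burden, is either simple or has the strict order property. It follows that every strong Ehrenfeucht theory has the strict order property.
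\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

\subsection{Introduction}
Shelah \cite{Sh71} proved that an unstable dependent theory defines a partial order with an infinite chain. Much of the study of dependent theories starts from this fact. Usvyatsov \cite{Us} uses it to characterize hereditarily stable types by the absence of an order. He then proposes to analyze arbitrary types by means of a stable-like part and an order, with finiteness of weight in strongly dependent theories as the first tool.

Finiteness of weight makes sense without dependence. Adler \cite{Ad} calls a theory \emph{strong} if no finite tuple can divide in infinitely many independent ways. The dependent strong theories are the strongly dependent ones, and the simple strong theories are those in which all finitary types have finite weight. There are important strong theories which are neither dependent nor simple, such as ultraproducts of the $p$-adic fields \cite{Ch1} and bounded pseudo real closed fields carrying an order \cite{Mo}. In this setting simplicity takes the place of stability, and one first has to know whether order is still the only obstruction. We show that it is.

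\begin{main}
A strong theory is simple if and only if it does not have the strict order property.
\end{main}

Strong theories are $\NTP$. Whether Shelah's theorem has an analogue for simplicity inside $\NTP$ is a well known question about that class; see \cite{Ch1} for the general theory, and \cite{Ba} for recent work on dichotomies below the strict order property. The Main Theorem answers the question for strong theories. For an arbitrary $\NTP$ theory the proof gives a trichotomy (Theorem \ref{thm:ntp}): the theory is simple, or it has the strict order property, or a single finite tuple takes part in infinitely many independent instances of $\SOP_3$.

The closest earlier result is Chernikov's theorem $\SOP_2=\SOP_3$ \cite{Ch2}. Together with Shelah's dichotomy for the tree property, it shows that a nonsimple $\NTP$ theory has $\SOP_3$. This gives a definable relation with an infinite chain and no directed triangles. Our task is to obtain a transitive relation. Shelah's argument does not suffice, because it needs a bound on the alternation of a formula along an indiscernible sequence, and the independence property may destroy such bounds.

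As an application we consider Ehrenfeucht theories, that is, countable theories with finitely many, but more than one, countable models. Conjecture 1 in the survey of Pillay and Tanovi\'c \cite{PT} says that all of them have the strict order property. We prove this for strong theories. This extends the theorems of Lachlan \cite{La} on superstable theories and Kim \cite{Ki} on supersimple ones.

Two ideas in the proof are borrowed. Passing from a consistent pattern to an inconsistent one by adjacent transpositions comes from \cite{Sh71}. Working inside a maximal family of independent cuts comes from Simon \cite{Si}. The ingredient which replaces bounded alternation is the Separation Lemma \ref{lem:sep}.

\medskip
Section 2 introduces cuts and explains how to find them. It applies to all theories.

Section 3 shows that a nonsimple $\NTP$ theory has a cut. This also follows from \cite{Ch2}, but the case we need has a short direct proof.

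Section 4 proves the Separation Lemma.

Section 5 is the heart of the paper. It shows that a cut can either be replaced by two independent cuts, or be replaced by a chain of definable sets.

Section 6 deduces the Main Theorem and its consequences.

\subsection{Notations}
We work in a monster model $\fC$ of a complete theory $T$. Formulae have no parameters unless these are displayed or mentioned. The variable $x$ is a finite tuple. Terms of sequences may be infinite tuples; a formula then involves only finitely many of their coordinates. Dummy variables are ignored.

Intervals are open intervals of $\Q$. Let $S=\langle s_i:i\in\Q\rangle$ and $U\subseteq\Q$. An \emph{$m$-tuple from $U$} is a tuple $\bar s=(s_{i_1},\ldots,s_{i_m})$ with $i_1<\cdots<i_m$ in $U$. We write $\bar s<\bar s'$ if all indices of $\bar s$ are smaller than all indices of $\bar s'$. If $S$ is indiscernible, a finite or infinite sequence is \emph{similar} to $S$ if its increasing tuples have the same types as those of $S$.

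\subsection{Preliminaries}
An \emph{inp-pattern} of depth $\kappa$ in a partial type $\pi(x)$ consists of formulae $\chi_\al(x,y_\al)$, natural numbers $k_\al$ and tuples $b_{\al,j}$, for $\al<\kappa$ and $j<\om$, such that
\begin{itemize}
\item each row $\{\chi_\al(x,b_{\al,j}):j<\om\}$ is $k_\al$-inconsistent;
\item $\pi(x)\cup\{\chi_\al(x,b_{\al,\nu(\al)}):\al<\kappa\}$ is consistent for each $\nu\colon\kappa\to\om$.
\end{itemize}
The type $\pi$ is \emph{strong} if it has no inp-pattern of depth $\om$. It has \emph{finite burden} if the depths of its inp-patterns have a finite bound. The theory has one of these properties if $x=x$ has it for every finite tuple $x$.

The theory is $\NTP$ if there is no inp-pattern of depth $\om$ with the same formula in every row and all $k_\al=2$. By compactness, for each formula there is then a finite bound on the depth of such patterns. Strong theories are $\NTP$.

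Sequences are \emph{mutually indiscernible} over $B$ if each is indiscernible over $B$ together with all the others. The following is the usual consequence of Ramsey's theorem and compactness; see \cite{Ch1}.

\begin{fct}\label{fct:ramsey}
Let $I_0,\ldots,I_{n-1}$ be infinite sequences and $B$ a set. There are $\Q$-indexed sequences $I'_0,\ldots,I'_{n-1}$, mutually indiscernible over $B$, with the following property. If a formula over $B$ holds for every choice of increasing tuples from $I_0,\ldots,I_{n-1}$, then it holds for every choice of increasing tuples from $I'_0,\ldots,I'_{n-1}$.
\end{fct}

The next fact combines Shelah's dichotomy for the tree property \cite[III.7.11]{Sh90} with the existence of strongly indiscernible trees \cite{TT,KKS}.

\begin{fct}\label{fct:tree}
Suppose that $T$ is $\NTP$ and not simple. Then there are a formula $\chi(v,x)$ and finite tuples $\langle b_\eta:\eta\in\om^{<\om}\rangle$ such that
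\begin{enumerate}
\item the formulae $\chi(v,b_\eta)$ along any branch are jointly consistent;
\item $\chi(v,b_\eta)\land\chi(v,b_\nu)$ is inconsistent for incomparable $\eta,\nu$;
\item for $\eta_1\lhd\cdots\lhd\eta_m$, the type of $(b_{\eta_1},\ldots,b_{\eta_m})$ depends only on $m$.
\end{enumerate}
\end{fct}

\subsection{Global Assumptions}
Throughout, $\pi(x)$ is a partial type over a small set $A$. Nothing is assumed about $T$ unless we say so.

\section{Cuts, profiles and mixing}

\begin{dfn}\label{dfn:cut}
A \emph{shape} of depth $n\le\om$ is a sequence $\sigma$ of pairs of formulae $(\ph_\al(x,y_\al),\psi_\al(x,y_\al))$, $\al<n$. A \emph{cut} of shape $\sigma$ in $\pi$ consists of sequences $\langle a_{\al,i}:i\in\Q\rangle$, $\al<n$, such that
\begin{itemize}
\item[(C1)] $\psi_\al(x,a_{\al,i})\land\ph_\al(x,a_{\al,j})$ is inconsistent whenever $i<j$;
\item[(C2)] for each $\eta\in\Q^n$ the following type is consistent:
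\[
\Sigma_\eta(x)=\pi(x)\cup\{\ph_\al(x,a_{\al,i}):i<\eta(\al)\}\cup\{\psi_\al(x,a_{\al,i}):i>\eta(\al)\}.
\]
\end{itemize}
If there is such a cut, we say that $\sigma$ is \emph{realized} in $\pi$. A pair of the form $(\ph,\neg\ph)$ is called \emph{strict}.
\end{dfn}

A cut of depth one is a familiar way of presenting $\SOP_3$; compare \cite{Sh96}.

\begin{obs}\label{obs:cut}
\begin{enumerate}
\item A cut of depth $n$ in $\pi$ gives an inp-pattern of depth $n$ in $\pi$.
\item A shape of depth $\om$ is realized in $\pi$ if all its finite initial segments are.
\item If a realized shape contains a strict pair $(\ph,\neg\ph)$, then $\ph$ has the strict order property.
\end{enumerate}
\end{obs}
\begin{proof}
For (i), use the rows $\{\ph_\al(x,a_{\al,2j})\land\psi_\al(x,a_{\al,2j+1}):j<\om\}$. They are 2-inconsistent by (C1), and the paths are consistent with $\pi$ by (C2). Clause (ii) is compactness. In (iii), the sets $\ph(\fC,a_i)$ decrease with $i$ by (C1), and they do so strictly by (C2).
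\end{proof}

For mutually indiscernible sequences it is enough to check (C2) at one point. The formulae may even use parameters from the sequences.

\begin{lem}\label{lem:local}
Let $n<\om$ and $B\supseteq A$. For $\al<n$ let $J_\al$ be an interval and $r_\al\in J_\al$, and suppose that the sequences $\langle s_{\al,i}:i\in J_\al\rangle$ are mutually indiscernible over $B$. Let $b$ be a finite tuple taken from $B$ and from terms $s_{\al,i}$ with $i\ne r_\al$. Let $e\models\pi$. Suppose that for each $\al$, and for tuples of the $\al$-th sequence of the appropriate length,
\begin{itemize}
\item[(a)] $\psi_\al(x,\bar s,b)\land\ph_\al(x,\bar s',b)$ is inconsistent whenever $\bar s<\bar s'$;
\item[(b)] $\ph_\al(e,\bar s,b)$ holds if $\bar s$ lies to the left of $r_\al$, and $\psi_\al(e,\bar s,b)$ holds if $\bar s$ lies to the right of $r_\al$.
\end{itemize}
Then $\langle(\ph_\al,\psi_\al):\al<n\rangle$ is realized in $\pi$.
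\end{lem}
\begin{proof}
Shrink each $J_\al$ around $r_\al$ so that it misses the indices used in $b$. The sequences are now mutually indiscernible over $Bb$. Choose tuples $\bar s_{\al,i}$ from $J_\al$, for $i\in\Q$, which increase with $i$, lie to the left of $r_\al$ for $i\le0$, and lie to its right for $i>0$. Put $a_{\al,i}=\bar s_{\al,i}b$.

Then (C1) holds by (a), and $e\models\Sigma_{\bar0}$ by (b). For $\eta\in\Q^n$, the map $a_{\al,i}\mapsto a_{\al,i+\eta(\al)}$ is elementary over $A$ and takes $\Sigma_{\bar0}$ to $\Sigma_\eta$. This gives (C2).
\end{proof}

For the rest of this section $S=\langle s_i:i\in\Q\rangle$ is an indiscernible sequence.

\begin{dfn}
\begin{enumerate}
\item A \emph{profile} is a set $\Lambda$ of formulae $\lambda(x,z_1,\ldots,z_m)$, where $m\ge0$ may vary and each $z_l$ has the length of $s_0$. For $U\subseteq\Q$ let
\[
\Lambda[U]=\{\lambda(x,\bar s):\lambda\in\Lambda,\ \bar s\text{ a tuple from }U\text{ of the right length}\}.
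\]
A single formula is regarded as a profile with one element.
\item Profiles $\Lambda$ and $\Lambda'$ \emph{mix} along $S$ if $\Lambda[U]\cup\Lambda'[V]$ is consistent for all disjoint $U,V\subseteq\Q$.
\end{enumerate}
\end{dfn}

By compactness it is enough to consider finite $U$ and $V$. So if two profiles mix along $S$, the same condition holds along any sequence similar to $S$, whatever its index set.

\begin{dfn}
Let $w=\Lambda_0\cdots\Lambda_{\ell-1}$ be a word whose letters are names of profiles. For each letter $\Lambda$ let $U_\Lambda$ be the union of the intervals $(j,j+1)$ with $\Lambda_j=\Lambda$. Put $w[S]=\bigcup_\Lambda\Lambda[U_\Lambda]$. We call $w$ \emph{good} for a partial type $\Sigma(x)$ if $\Sigma\cup w[S]$ is consistent, and \emph{bad} otherwise.
\end{dfn}

\begin{obs}\label{obs:words}
Let $S$ be indiscernible over the parameters of $\Sigma$.
\begin{enumerate}
\item A word which is good for $\Sigma$ stays good if an occurrence of a letter is deleted or doubled.
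\item Suppose that $u\Lambda\Lambda'v$ is good for $\Sigma$, and that $\Lambda$ and $\Lambda'$ do not mix. Then there are words $p,p^*$ in the letters $\Lambda,\Lambda'$ such that $upv$ is good, $up^*v$ is bad, and $p^*$ is obtained from $p$ by changing one occurrence of $\Lambda\Lambda'$ to $\Lambda'\Lambda$.
\end{enumerate}
\end{obs}
\begin{proof}
(i) Any finite part of the new type is carried into the old type by an increasing map of indices.

(ii) Take finite disjoint $U,V$ with $\Lambda[U]\cup\Lambda'[V]$ inconsistent. Reading $U\cup V$ from left to right gives a word $p_1$ in $\Lambda,\Lambda'$ such that $up_1v$ is bad. Let $p_0$ have the same letters as $p_1$, with all occurrences of $\Lambda$ first. By (i), $up_0v$ is good. We can pass from $p_0$ to $p_1$ by repeatedly changing $\Lambda\Lambda'$ to $\Lambda'\Lambda$, and goodness is lost at some step.
\end{proof}

A transposition which destroys goodness supplies the hypotheses of Lemma \ref{lem:local}.

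\begin{lem}\label{lem:swap}
Let $S$ be indiscernible over the parameters of $\Sigma$, let $w=\Lambda_0\cdots\Lambda_{\ell-1}$, and let $e\models\Sigma\cup w[S]$. Suppose that exchanging $\Lambda_{r-1}$ and $\Lambda_r$ gives a word $w^*$ which is bad for $\Sigma$. Then there are formulae $\ph,\psi$ and a finite tuple $b$ such that
\begin{itemize}
\item[(a)] $\psi(x,\bar s,b)\land\ph(x,\bar s',b)$ is inconsistent for all $\bar s<\bar s'$ from $(r-1,r+1)$;
\item[(b)] $\ph(e,\bar s,b)$ holds for all $\bar s$ from $(r-1,r)$, and $\psi(e,\bar s,b)$ holds for all $\bar s$ from $(r,r+1)$;
\item[(c)] $b$ is taken from the parameters occurring in $\Sigma$ and from terms $s_i$ with $i\notin\mathbb Z\cup(r-1,r+1)$.
\end{itemize}
\end{lem}
\begin{proof}
The two exchanged letters are distinct, since $w^*\neq w$. Take a finite inconsistent subset of $\Sigma\cup w^*[S]$. Let $\psi(x,\bar s,b)$ be the conjunction of those of its formulae which come from the letter $\Lambda_r$, and let $\ph(x,\bar s',b)$ be the conjunction of the others. Here $\bar s$ is from $(r-1,r)$, $\bar s'$ is from $(r,r+1)$, and $b$ lists the remaining parameters. We may assume that $\bar s$ and $\bar s'$ have the same positive length. Then (c) holds, and (a) follows by indiscernibility.

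Now replace $\bar s$ by any tuple from $(r,r+1)$. Its position relative to the indices outside $(r-1,r+1)$ does not change. So every conjunct of $\psi$ becomes a member of $w[S]$. In the same way, replacing $\bar s'$ by a tuple from $(r-1,r)$ turns every conjunct of $\ph$ into a member of $\Sigma\cup w[S]$. This proves (b).
\end{proof}

\section{Cuts and the tree property}

\begin{prp}\label{prp:exists}
If $T$ is $\NTP$ and not simple, then for some finite tuple $x$ there is a cut of depth one in $x=x$.
\end{prp}
\begin{proof}
Take $\chi(v,x)$ and $\langle b_\eta\rangle$ from Fact \ref{fct:tree}. The sequence $\langle b_{0^j}:j<\om\rangle$ is indiscernible. Let $S$ be a $\Q$-indexed sequence similar to it. The instances of $\chi$ along any sequence similar to $S$ are jointly consistent.

Let $\Lambda$ be the profile which says that $x$ continues the sequence:
\[
\Lambda=\{\lambda(x,z_1,\ldots,z_m):\ \models\lambda(s_{m+1},s_1,\ldots,s_m)\}.
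\]
Let $\delta(x,z)$ be $\neg\exists v\,(\chi(v,x)\land\chi(v,z))$. The tuple $b_{0^k1}$ satisfies $\Lambda$ on $\langle b_{0^j}:j\le k\rangle$ and $\delta$ on $\langle b_{0^j}:j>k\rangle$. By compactness the word $\Lambda\delta$ is good for $x=x$. If $\Lambda$ and $\delta$ do not mix, then Observation \ref{obs:words}(ii), Lemma \ref{lem:swap} and Lemma \ref{lem:local} give a cut. So we assume that they mix, and contradict $\NTP$.

Fix $n,k<\om$. Let $I$ be a finite sequence similar to $S$, with terms labelled $c_\nu$ for $\nu\in k^n$, in any order. Fix $\al<n$. We build finite sequences $I_0=I,I_1,\ldots,I_k$, all similar to $S$. To obtain $I_{j+1}$ from $I_j$, delete all $c_\nu$ with $\nu(\al)=j$, and append a tuple $d_{\al,j}$ which satisfies $\delta(d_{\al,j},c_\nu)$ for every deleted $c_\nu$. Since $\Lambda$ and $\delta$ mix, this can be done so that $I_{j+1}$ is similar to $S$.

Choose $e_{\al,j}$ satisfying $\chi(v,c)$ for all terms $c$ of $I_j$, and consider the row
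\[
\chi(e_{\al,j},z)\land\delta(d_{\al,j},z)\qquad(j<k).
\]
If $\nu(\al)=j$, then $c_\nu$ satisfies its $j$-th formula. If $j<j'$, then $d_{\al,j}$ is a term of $I_{j'}$, so $\chi(e_{\al,j'},d_{\al,j})$ holds. Hence $\chi(e_{\al,j'},z)$ contradicts $\delta(d_{\al,j},z)$, and the row is 2-inconsistent.

Doing this for each $\al<n$, we obtain $n$ rows of length $k$, all given by one formula, in which $c_\nu$ realizes the path $\nu$. As $n$ and $k$ are arbitrary, compactness shows that $T$ is not $\NTP$.
\end{proof}

\section{Thickenings and separation}

In this section $T$ is $\NTP$. We fix an indiscernible sequence $C=\langle c_i:i\in\Q\rangle$ and formulae $\ph(x,y)$, $\psi(x,y)$ such that
\begin{equation}\label{eq:hard}
\psi(x,c_i)\land\ph(x,c_j)\text{ is inconsistent for }i<j.
\end{equation}
A tuple need not satisfy either $\ph$ or $\psi$ along $C$. We shall enlarge the terms of $C$ so that no behaviour of a tuple along the sequence can mix with both formulae. Put
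\[
\theta(y;x,z)=\ph(x,y)\land\neg\exists x'\,(\psi(x',z)\land\ph(x',y)).
\]

\begin{dfn}
A \emph{thickening} of $C$ of depth $n<\om$ is an indiscernible sequence $S$ with terms
\[
s_i=\bigl(c_i,\ \langle d_{i,\nu}:\nu\in\om^n\rangle,\ q\bigr)\qquad(i\in\Q),
\]
where $q=\langle q_{\al,j}:\al<n,\ j<\om\rangle$ does not depend on $i$, such that
\begin{itemize}
\item[(T1)] for each $\nu$, inserting $d_{i,\nu}$ immediately after $c_i$ for all $i$ gives a sequence similar to $C$;
\item[(T2)] for each $\al<n$, the row $\{\theta(y;q_{\al,j}):j<\om\}$ is 2-inconsistent;
\item[(T3)] $\theta(d_{i,\nu};q_{\al,\nu(\al)})$ holds for all $i$, $\nu$ and $\al$.
\end{itemize}
With a thickening we associate the profiles $\Phi$ and $\Psi$ given by
\[
\Phi(x,s_i)=\{\ph(x,d_{i,\nu}):\nu\in\om^n\},\qquad\Psi(x,s_i)=\{\psi(x,c_i)\}.
\]
\end{dfn}

Call a profile $t$ \emph{complete} if $t[\Q]$ is consistent and $t$ contains $\lambda$ or $\neg\lambda$ for every formula $\lambda(x,z_1,\ldots,z_m)$. Equivalently, $t$ describes the type of a pair $(e,S')$, where $S'$ is an $\om$-sequence similar to $S$ and indiscernible over $e$. So the complete profiles form a closed subset of a Stone space.

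\begin{lem}\label{lem:grow}
Let $S$ be a thickening of $C$ of depth $n$. If some complete profile $t$ mixes with both $\Phi$ and $\Psi$ along $S$, then $C$ has a thickening of depth $n+1$.
\end{lem}
\begin{proof}
Fix negative rationals $i_0<i_1<\cdots$. For $j<\om$ let
\[
U_j=\{i_0,\ldots,i_j\}\cup(0,\infty),\qquad V_j=\{i_l:l>j\}.
\]
Since $t$ mixes with $\Psi$, there is $e_j\models t[U_j]\cup\Psi[V_j]$.

We next find tuples $s^j_i$, for $i>0$, such that
\begin{itemize}
\item inserting $s_i^j$ immediately after $s_i$ in $\langle s_i:i\in U_j\rangle$, for all $i>0$, gives a sequence similar to $S$;
\item $\Phi(e_j,s^j_i)$ holds for all $i>0$.
\end{itemize}
Start with any insertion satisfying the first condition. Since $t$ mixes with $\Phi$, some $e'$ satisfies $t[U_j]$ and satisfies $\Phi$ on the inserted terms. Since $t$ is complete, $e'$ and $e_j$ have the same type over $\langle s_i:i\in U_j\rangle$. An automorphism which fixes this sequence and takes $e'$ to $e_j$ gives the required tuples.

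The last component of $s^j_i$ is again $q$, because that component is constant along $S$. Write $d^j_{i,\nu}$ for the components of $s^j_i$ corresponding to $d_{i,\nu}$. They satisfy (T3) for the $n$ old rows.

Define a new row by $q_{n,j}=(e_j,c_{i_j})$. We check that $\theta(d^j_{i,\nu};q_{n,j})$ holds. Its first conjunct $\ph(e_j,d^j_{i,\nu})$ is part of $\Phi(e_j,s^j_i)$. Since $i_j\in U_j$, (T1) shows that $(c_{i_j},d^j_{i,\nu})$ has the type of an increasing pair from $C$. So the second conjunct follows from \eqref{eq:hard}.

The new row is 2-inconsistent. Indeed, let $j<l$. Then $\psi(e_j,c_{i_l})$ holds, as $i_l\in V_j$. If $y$ satisfies $\theta(y;q_{n,j})$, then $\ph(e_j,y)$ holds as well. So $e_j$ refutes the second conjunct of $\theta(y;q_{n,l})$.

Consider now the sequence
\[
\bigl(c_i,\ \langle d^j_{i,\nu}:(\nu,j)\in\om^{n+1}\rangle,\ \langle q_{\al,j}:\al\le n,\ j<\om\rangle\bigr)\qquad(i>0).
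\]
We have verified (T2) and (T3) for it. For fixed $(\nu,j)$, the sequence which alternates $c_i$ and $d^j_{i,\nu}$ is similar to $C$, by (T1) applied to the sequence which alternates $s_i$ and $s^j_i$. So (T1) holds too. These properties survive when we make the sequence indiscernible by Fact \ref{fct:ramsey}. Its first components then form a sequence similar to $C$, and an automorphism moves them onto $C$.
\end{proof}

\begin{lem}[Separation Lemma]\label{lem:sep}
There are a thickening $S$ of $C$ and a formula $\tau(x,z_1,\ldots,z_m)$ such that, along $S$,
\begin{enumerate}
\item $\Phi$ and $\neg\tau$ do not mix;
\item $\tau$ and $\Psi$ do not mix.
\end{enumerate}
\end{lem}
\begin{proof}
A thickening of depth $0$ exists by compactness. A thickening of depth $n$ gives an inp-pattern of depth $n$ for the fixed formula $\theta$, with 2-inconsistent rows. Since $T$ is $\NTP$, there is a thickening $S$ of maximal depth.

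Let $\mathcal L$ be the set of complete profiles which mix with $\Phi$, and $\mathcal R$ the set of those which mix with $\Psi$. Both are closed, since a failure to mix is witnessed by finitely many formulae. By Lemma \ref{lem:grow} they are disjoint. So some formula $\tau$ belongs to every member of $\mathcal L$ and to no member of $\mathcal R$.

Suppose that $\Phi$ and $\neg\tau$ mix. Take $e$ satisfying $\neg\tau$ on all tuples from $\langle s_{2j}:j<\om\rangle$, and $\Phi$ on all $s_{2j+1}$. Apply Fact \ref{fct:ramsey} over $e$ to the sequence of pairs $(s_{2j},s_{2j+1})$. The first components of the new pairs determine a complete profile $t$ of $e$, and $\neg\tau\in t$. Every finite two-coloured order embeds in an infinite alternating one, so $t$ mixes with $\Phi$. Thus $t\in\mathcal L$, contrary to the choice of $\tau$. This proves (i). The proof of (ii) is the same.
\end{proof}

\section{From cuts to chains}

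\begin{prp}\label{prp:main}
Let $T$ be $\NTP$, and let $\sigma$ be a shape of finite depth $n\ge0$. Suppose that some extension of $\sigma$ by one pair is realized in $\pi$, and that no extension of $\sigma$ by two pairs is. Then some extension of $\sigma$ by a strict pair is realized in $\pi$.
\end{prp}
\begin{proof}
Let $I_0,\ldots,I_{n-1},C$ be a cut of shape $\sigma^\frown(\ph,\psi)$ in $\pi$, with $C=\langle c_i:i\in\Q\rangle$. For $\eta\in\Q^n$ let $\Sigma_\eta$ be the type in (C2) for $I_0,\ldots,I_{n-1}$. Let $B$ be the union of $A$ and these $n$ sequences.

\medskip\noindent\emph{Step 1. Thickening the last sequence.}
For $i\in\Q$ and $\eta\in\Q^n$, choose $e_{i,\eta}\models\Sigma_\eta$ such that
\[
\ph(e_{i,\eta},c_j)\ \text{ for }j<i,\qquad\psi(e_{i,\eta},c_j)\ \text{ for }j>i.
\]
Adjoin to $c_i$, as further coordinates, all the $e_{i,\eta}$ and a fixed enumeration of $B$. By Fact \ref{fct:ramsey}, applied over $B$, we may assume that the enlarged sequence $C$ is indiscernible. Condition \eqref{eq:hard} and the properties of the $e_{i,\eta}$ are preserved.

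Take $S$, $\Phi$, $\Psi$ and $\tau(x,z_1,\ldots,z_m)$ from the Separation Lemma. The sequence $S$ is indiscernible over $B$, since each of its terms enumerates $B$. For $i<0$, (T1) shows that $(d_{i,\nu},c_0)$ has the same type as $(c_i,c_0)$. So $\ph(e_{0,\eta},d_{i,\nu})$ holds. Therefore
\begin{equation}\label{eq:all}
e_{0,\eta}\models\Sigma_\eta\cup\Phi[(-\infty,0)]\cup\Psi[(0,\infty)]\qquad\text{for every }\eta\in\Q^n.
\end{equation}

\medskip\noindent\emph{Step 2. Mutual indiscernibility.}
Apply Fact \ref{fct:ramsey} to $I_0,\ldots,I_{n-1}$ over $S$, obtaining $I'_0,\ldots,I'_{n-1}$. These sequences satisfy (C1). Let $\Sigma$ be the type $\Sigma_{\bar0}$ defined from them. Note that $\Sigma$ does not mention their terms of index $0$.

The indiscernibility of $S$ over $B$ is expressed by formulae over $S$ which hold for all increasing tuples from the $I_\al$. So $S$ is indiscernible over $A$ and the $I'_\al$. Hence $I'_0,\ldots,I'_{n-1},S$ are mutually indiscernible over $A$.

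Similarly, since \eqref{eq:all} holds for every $\eta$, the formula asserting the consistency of a given finite part of it holds for all increasing tuples from the $I_\al$. So it holds for the $I'_\al$. It follows that the word $\Phi\Psi$ is good for $\Sigma$. From now on, good and bad refer to $\Sigma$.

\medskip\noindent\emph{Step 3. Using maximality.}
\begin{clm}
The word $\Phi\,(\neg\tau)\,\tau\,\Psi$ is bad.
\end{clm}
Suppose that it is good. Since $\Phi$ and $\neg\tau$ do not mix, Observation \ref{obs:words}(ii) gives words $p,p^*$ in these two letters, differing by an adjacent transposition, such that $p\tau\Psi$ is good and $p^*\tau\Psi$ is bad. Since $\tau$ and $\Psi$ do not mix, it then gives words $v,v^*$ in $\tau,\Psi$, differing by an adjacent transposition, such that $pv$ is good and $pv^*$ is bad. The word $v$ contains $\tau\Psi$. So $p^*v$ is bad, by Observation \ref{obs:words}(i).

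Let $e\models\Sigma\cup(pv)[S]$. Let $r$ and $r'$ be the positions of the two transpositions in $pv$. The intervals $J=(r-1,r+1)$ and $J'=(r'-1,r'+1)$ are disjoint. Apply Lemma \ref{lem:swap} at $r$ and at $r'$, with the same $e$. We obtain pairs $(\ph',\psi')$ and $(\ph'',\psi'')$. By clause (c) of that lemma, their parameters are not taken from the indices $r,r'$ of $S$, nor from the index $0$ of any $I'_\al$.

The $n+2$ sequences
\[
I'_0,\ \ldots,\ I'_{n-1},\quad\langle s_i:i\in J\rangle,\quad\langle s_i:i\in J'\rangle
\]
are mutually indiscernible over $A\cup\{s_i:i\notin J\cup J'\}$. Lemma \ref{lem:local} applies to them, with the points $0,\ldots,0,r,r'$ and the tuple $e$. It shows that $\sigma^\frown(\ph',\psi')^\frown(\ph'',\psi'')$ is realized in $\pi$. This contradicts our hypothesis and proves the Claim.

\medskip\noindent\emph{Step 4. The chain.}
Call a tuple from $S$ of length at least $m$ \emph{positive} for $x$ if all its $m$-subtuples $\bar s$ satisfy $\tau(x,\bar s)$. Call it \emph{negative} for $x$ if all of them satisfy $\neg\tau(x,\bar s)$.

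By the Claim, compactness and indiscernibility, there are $N\ge m$ and a conjunction $\gamma(x,b)$ of formulae from $\Sigma\cup\Phi[(0,1)]\cup\Psi[(3,4)]$ with the following property:
\begin{itemize}
\item[$(*)$] if $\gamma(x,b)$ holds, then there are no $N$-tuples $\bar s<\bar s'$ from $(1,3)$ with $\bar s$ negative and $\bar s'$ positive for $x$.
\end{itemize}
The two failures of mixing in the Separation Lemma are witnessed by finite sets of indices. So, after increasing $N$, we also have:
\begin{itemize}
\item[$(**)$] if $x\models\Phi[U]$, then no $N$-tuple from $U$ is negative for $x$; if $x\models\Psi[U]$, then no $N$-tuple from $U$ is positive for $x$.
\end{itemize}
By the finite Ramsey theorem there is $M$ such that, for every $x$, every $M$-tuple has an $N$-subtuple which is positive or negative. Let $\lambda(x,z_1,\ldots,z_M,b)$ be the formula
\[
\gamma(x,b)\ \land\ \text{``some $N$-subtuple of $(z_1,\ldots,z_M)$ is positive for $x$''}.
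\]

Let $\bar s<\bar s'$ be $M$-tuples from $(1,3)$, and suppose that $\lambda(x,\bar s',b)$ holds. By $(*)$, $\bar s$ has no negative $N$-subtuple. So it has a positive one, and $\lambda(x,\bar s,b)$ holds. Thus $\neg\lambda(x,\bar s,b)\land\lambda(x,\bar s',b)$ is inconsistent.

By Step 2 the word $\Phi\Phi\Psi\Psi$ is good, so there is
\[
e\models\Sigma\cup\Phi[(0,1)\cup(1,2)]\cup\Psi[(2,3)\cup(3,4)].
\]
Then $\gamma(e,b)$ holds. By $(**)$, $\lambda(e,\bar s,b)$ holds for every $M$-tuple $\bar s$ from $(1,2)$ and fails for every $M$-tuple from $(2,3)$. Apply Lemma \ref{lem:local} to the sequences $I'_0,\ldots,I'_{n-1},\langle s_i:1<i<3\rangle$, with the points $0,\ldots,0,2$. It shows that $\sigma^\frown(\lambda,\neg\lambda)$ is realized in $\pi$.
\end{proof}

\begin{thm}\label{thm:local}
Let $T$ be $\NTP$, and suppose that $\pi(x)$ has a cut of depth one but no cut of depth $\om$. Then there are a formula $\lambda(x,y)$ and tuples $a_i$, $i\in\Q$, such that for $i<j$ we have $\lambda(\fC,a_j)\subseteq\lambda(\fC,a_i)$, and the difference contains a realization of $\pi$.
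\end{thm}
\begin{proof}
Call a finite shape \emph{extendable} if some extension of it by one pair is realized in $\pi$. The empty shape is extendable. Suppose that every extendable shape had a realized extension by two pairs. Then every extendable shape would have an extendable extension by one pair. This would give a shape of depth $\om$ all of whose finite initial segments are realized, contrary to Observation \ref{obs:cut}(ii).

So Proposition \ref{prp:main} applies to some $\sigma$. The last sequence of the resulting cut is as required.
\end{proof}

\begin{thm}\label{thm:ntp}
Let $T$ be $\NTP$. Then $T$ is simple, or $T$ has the strict order property, or for some finite tuple $x$ there is a cut of depth $\om$ in $x=x$.
\end{thm}
\begin{proof}
Combine Proposition \ref{prp:exists} and Theorem \ref{thm:local}.
\end{proof}

\section{Strong theories and the number of countable models}

We can now prove the Main Theorem.

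\begin{thm}\label{thm:main}
Let $T$ be strong. The following are equivalent:
\begin{enumerate}
\item $T$ is not simple.
\item $T$ has $\SOP_n$ for some $n\ge3$.
\item $T$ has $\SOP_n$ for all $n\ge3$.
\item $T$ has the strict order property.
\end{enumerate}
\end{thm}
\begin{proof}
The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii)$\Rightarrow$(i) hold in every theory \cite{Sh96}. A strong theory is $\NTP$, and by Observation \ref{obs:cut}(i) it has no cut of depth $\om$. So (i)$\Rightarrow$(iv) follows from Theorem \ref{thm:ntp}.
\end{proof}

A reduct of a strong theory is strong. So, for example, every reduct of an ultraproduct of $p$-adic fields, or of a bounded pseudo real closed field, is simple unless it has the strict order property.

In finite burden, independent cuts can all be replaced by chains at the same time.

\begin{cor}
Let $T$ be $\NTP$ and let $\pi$ have finite burden. If $\pi$ has a cut of depth $n$, then it has a cut of depth $n$ all of whose pairs are strict.
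\end{cor}
\begin{proof}
By Observation \ref{obs:cut}(i) the depths of cuts in $\pi$ are bounded. Since rows may be deleted, we may assume that $n$ is the largest depth. Take a realized shape of depth $n$, and permute it so that a given pair comes last. Proposition \ref{prp:main} replaces that pair by a strict one and keeps the other pairs. Repeat this $n$ times.
\end{proof}

We turn to Ehrenfeucht theories. Let $p\in S(\emptyset)$, and let $a,b\models p$. Write $a\to b$ if $a$ \emph{semi-isolates} $b$, that is, some formula in $\tp(b/a)$ implies $p$. This relation is transitive. Write $a\succ b$ if $a\to b$ and not $b\to a$.

\begin{fct}\label{fct:ehr}
\begin{enumerate}
\item \textup{(Benda \cite{Be})} An Ehrenfeucht theory has prime models over finite tuples. It has a nonisolated finitary type $p\in S(\emptyset)$ such that every model realizing $p$ realizes all finitary types over $\emptyset$.
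\item \textup{(Kim \cite{Ki})} In a simple theory, if $a,b\models p$ and $a\succ b$, then $\tp(a/b)$ forks over $\emptyset$.
\end{enumerate}
\end{fct}

\begin{thm}\label{thm:ehr}
Every strong Ehrenfeucht theory has the strict order property.
\end{thm}
\begin{proof}
Otherwise $T$ is simple, by Theorem \ref{thm:main}. From here we follow the argument of \cite{Ki}, checking that it needs only strongness. We use the forking calculus of simple theories freely; see \cite{Wa}.

Take $p$ from Fact \ref{fct:ehr}(i). For every finite tuple $c$ there is $a\models p$ with $\tp(c/a)$ isolated. Since $p$ is nonisolated, compactness gives $b,c\models p$ with $b\not\to c$. If $a\models p$ and $\tp(bc/a)$ is isolated, then $a\succ b$, since $b\to a$ would give $b\to c$. Hence every realization of $p$ lies $\succ$-below another one.

Now let $b,c\models p$ be independent over $\emptyset$. Take $a'\models p$ with $\tp(bc/a')$ isolated, and take $a\succ a'$. Then $a\succ b$ and $a\succ c$. Put $a_0=a$. Choose $a_{n+1},c_n$ successively so that $a_na_{n+1}c_n\equiv abc$, and $a_{n+1}c_n$ is independent from $c_{<n}$ over $a_n$. By induction $\{a_n,c_0,\ldots,c_{n-1}\}$ is independent over $\emptyset$. Also $a\succ c_n$ for all $n$. So by Fact \ref{fct:ehr}(ii) there are formulae $\chi_n(x,c_n)\in\tp(a/c_n)$ which divide over $\emptyset$.

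Choose successively a Morley sequence $I_n=\langle c_{n,j}:j<\om\rangle$ in $\tp(c_n/I_{<n}c_{>n})$, with $c_{n,0}=c_n$. Inductively, $I_0,\ldots,I_n,c_{n+1},c_{n+2},\ldots$ are independent, and $I_n$ is a Morley sequence over $\emptyset$. By Kim's lemma, $\{\chi_n(x,c_{n,j}):j<\om\}$ is $k_n$-inconsistent for some $k_n$. Every tuple $(c_{0,j_0},\ldots,c_{n,j_n})$ has the type of $(c_0,\ldots,c_n)$, as we see by changing its entries from last to first. So all paths are consistent. We have found an inp-pattern of depth $\om$, a contradiction.
\end{proof}

\begin{dsc}
Apart from implying $\NTP$, strongness was used in Theorem \ref{thm:main} only to exclude cuts of depth $\om$. So that theorem holds for every $\NTP$ theory without such cuts, even if its types have infinite weight.

The argument has two limitations. The order it produces is partial, and we have not shown that a nonsimple strong theory interprets an infinite linear order. Also, the proof of Theorem \ref{thm:ehr} uses finiteness of weight a second time, so it does not decide whether there is a stable Ehrenfeucht theory.
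\end{dsc}

\end{document}
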